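\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Finding general subgraphs using edge queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask which graphs $H$ can be found in $G(n,p)$ by an algorithm that has unlimited time but may query only $n^\delta$ pairs, either adaptively or in $\ell$ rounds. For graphs of large degree, we show that the answer is governed by an orientation problem on $H$. For every fixed $\ell$ we give an algorithm and an impossibility result that match for all $H$ on $n^{o(1)}$ vertices with maximum degree of order $\log_{1/p}n$, up to the deletion of an arbitrarily small number of edges per vertex relative to that degree. For fully adaptive algorithms we do the same for all dense graphs and all expanders. The deletion is unnecessary if such a graph is regular or has no large sparse set. We also determine, by a variational formula, the largest subgraph of density $\eta$ that can be found in $G(n,1/2)$ in $\ell$ rounds, and we prove that every additional round helps when $\eta$ is close enough to $1/2$.
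\end{abstract}

\noindent\emph{Keywords and phrases:} Random graphs, subgraph query problem, adaptive algorithms, orientations, dense subgraphs\\
\emph{MSC2020 codes:} 05C80, 05C85, 68Q17, 68Q87

\section{Introduction}\label{sec:intro}

How much of a random graph must be inspected to find a prescribed subgraph in it? This is the Subgraph Query Problem of Ferber, Krivelevich, Sudakov and Vieira \cite{FKSV1,FKSV2}, who studied Hamilton cycles and long paths. An algorithm learns the graph by asking whether given pairs are edges, and only these queries are counted. It is \emph{$\ell$-adaptive} if it submits its queries in $\ell$ rounds, each chosen on the basis of the earlier ones, and \emph{fully adaptive} if there is no such restriction. For planted versions of the problem, see \cite{RS,Hul}.

Conlon, Fox, Grinshpun and He \cite{CFGH} studied the number $f(H,p)$ of queries needed to find a fixed graph $H$ with probability $1/2$ in the infinite random graph $G(\infty,p)$. They showed that, for small $p$, the exponent $\log_{1/p}f(K_k,p)$ lies between $(2-\sqrt2)k-O(1)$ and $2k/3+O(1)$. A $d$-degenerate graph can be built one vertex at a time with $O(p^{-d})$ queries. Alweiss, Ben Hamida, He and Moreira \cite{AHHM} improved this by a slowly growing factor when $d\ge2$.

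Feige, Gamarnik, Neeman, R\'acz and Tetali \cite{FGNRT} asked for the supremum $\alpha_\star(\delta,\ell)$ of those $\alpha$ for which a clique of size $\alpha\log_2n$ can be found in $G(n,1/2)$ with $n^\delta$ queries in $\ell$ rounds. They gave a three-round algorithm that reaches $1+\delta/2$. The upper bound $1+\sqrt{1-(2-\delta)^2/2}$ for fully adaptive algorithms was proved in \cite{AHHM}, and Feige and Ferster \cite{FF} settled the case $\ell=2$, $\delta\le6/5$. Cs\'oka and Pongr\'acz \cite{CP} improved the upper bounds for every finite $\ell\ge3$. They also asked for the analogous quantity $\alpha_\star(\delta,\ell,\eta)$ for subgraphs of edge density at least $\eta$, and gave upper bounds on it for $\eta>3/4$.

In this paper we treat general target graphs and every number of rounds. We use the following setting throughout. The exponent $\delta\in[1,2]$ is fixed, $p\le1/2$, and logarithms are to the base $b=1/p$. We assume that
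\[
L=\log n\to\infty,\qquad H\text{ has }k=n^{o(1)}\text{ vertices and maximum degree }\Delta=\Theta(L).
\]
Both $p$ and $H$ may depend on $n$. This includes graphs of logarithmic size in $G(n,1/2)$, as well as fixed graphs of large degree when $p$ is small.

Given an orientation of $H$, let $d^+(x)$ be the out-degree of $x$, and let $d^\circ(x)$ be the number of arcs leaving $x$ that lie on a directed cycle. Define $\lambda_\delta(H)$ as the least $w$ for which $H$ has an orientation with
\[
d^+(x)\le w\ \text{ for every vertex }x,\qquad d^\circ(x)+d^\circ(y)\le\delta w\ \text{ for every arc $xy$ on a directed cycle}.
\]
Acyclic orientations show that $\lambda_\delta(H)$ is at most the degeneracy of $H$. At the other extreme, $\lambda_2(H)=\lceil\max_Se(S)/|S|\rceil$ by a theorem of Hakimi \cite{Hak}. This is the parameter that governs whether a copy of $H$ exists at all.

We call $H$ \emph{diffuse} if for every $\eps>0$ there is a $\gamma>0$ such that, for large $n$, every set $S$ of at most $\gamma k$ vertices spans at most $\eps\Delta|S|$ edges. We call $H$ \emph{locally dense} if for every $\gamma>0$ there is a $c>0$ such that, for large $n$, every set of at least $\gamma k$ vertices spans at least $ck\Delta$ edges. Every graph with $\Delta=\Omega(k)$ is diffuse. By the expander mixing lemma, a regular graph whose non-principal eigenvalues are $o(\Delta)$ has both properties.

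\begin{theorem}\label{thm:adaptive}
Let $H$ be diffuse and let $\eps>0$.
\begin{enumerate}[(a)]
\item If $\lambda_\delta(H)\le(1-\eps)L$, then a copy of $H$ can be found in $G(n,p)$ with high probability, using $n^\delta$ queries in a bounded number of rounds.
\item Suppose that a fully adaptive algorithm with $n^\delta$ queries finds a copy of $H$ with probability at least $n^{-o(k)}$. Then, for large $n$, one can delete at most $\eps kL$ edges of $H$ to obtain a graph $H'$ with $\lambda_\delta(H')\le(1+\eps)L$.
\item If $H$ is also locally dense, then (b) holds with $H'=H$.
\end{enumerate}
\end{theorem}

In Section~\ref{sec:plans} we define a refinement $\lambda_{\delta,\ell}(H)$, which also schedules the vertices and edges of $H$ in $\ell$ rounds. It answers the $\ell$-adaptive problem with no assumption on the structure of $H$.

\begin{theorem}\label{thm:rounds}
Let $\ell\in\N$ and $\eps>0$.
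\begin{enumerate}[(a)]
\item If $\lambda_{\delta,\ell}(H)\le(1-\eps)L$, then an $\ell$-adaptive algorithm with $n^\delta$ queries finds a copy of $H$ with high probability.
\item Suppose that an $\ell$-adaptive algorithm with $n^\delta$ queries finds a copy of $H$ with probability at least $n^{-o(k)}$. Then, for large $n$, one can delete at most $\eps kL$ edges of $H$ to obtain a graph $H'$ with $\lambda_{\delta,\ell}(H')\le(1+\eps)L$.
\end{enumerate}
\end{theorem}

For regular graphs the threshold depends on the degree alone.

\begin{corollary}\label{cor:regular}
Let $H$ be $d$-regular and let $\eps>0$. If $d\le(1+\delta/2-\eps)L$, then $H$ can be found with high probability using $n^\delta$ queries in three rounds. If $d\ge(1+\delta/2+\eps)L$, then every algorithm with $n^\delta$ queries and a bounded number of rounds fails with high probability. If $H$ is diffuse, the latter also holds for fully adaptive algorithms.
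\end{corollary}

The special case of cliques says that the algorithm of \cite{FGNRT} is optimal. In the infinite random graph we obtain the following.

\begin{corollary}\label{cor:infinite}
Consider a sequence of diffuse graphs $H$ with $\Delta\to\infty$, and values $p\le1/2$ with $\log_{1/p}k=o(\Delta)$. If $H$ is locally dense, then $f(H,p)=p^{-(1+o(1))\lambda_1(H)}$. If $H$ is $d$-regular, then $f(H,p)=p^{-(2/3+o(1))d}$.
\end{corollary}

The same method solves the problem of Cs\'oka and Pongr\'acz for each finite $\ell$. Let $p=1/2$ and $I(q)=1+q\log q+(1-q)\log(1-q)$, and let $\psi(c)$ be the largest $q\le1$ with $I(q)\le c$. The parameter $\lambda_{\delta,\ell}$ is defined more generally for \emph{weighted graphs}, in which each vertex $x$ has a mass $m_x$ and each pair $xy$ has a cost $\kappa_{xy}$. The \emph{density} of a weighted graph is $\sum_{x,y}m_xm_y\psi(\kappa_{xy})/(\sum_xm_x)^2$.

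\begin{theorem}\label{thm:dense}
For all $\delta\in[1,2]$, $\ell\in\N$ and $\eta\in(1/2,1)$, the number $\alpha_\star(\delta,\ell,\eta)$ is the supremum of the total mass of a weighted graph with $\lambda_{\delta,\ell}\le1$ and density at least $\eta$.
\end{theorem}

By Corollary~\ref{cor:regular}, a fourth round is of no use for cliques. For dense subgraphs the situation is different.

\begin{theorem}\label{thm:hierarchy}
For every $\delta\in[1,2)$, the limit of $I(\eta)\alpha_\star(\delta,\ell,\eta)$ as $\eta\downarrow1/2$ exists and is strictly increasing in $\ell\in\N$. Hence, for every $\ell$ and all $\eta$ sufficiently close to $1/2$,
\[
\alpha_\star(\delta,1,\eta)<\alpha_\star(\delta,2,\eta)<\dots<\alpha_\star(\delta,\ell,\eta).
\]
\end{theorem}

Three questions are not settled here. We do not determine the effect of the deleted edges when $H$ is irregular and has large sparse sets. We do not treat fully adaptive algorithms for graphs that are not diffuse. We also have no closed form for the supremum in Theorem~\ref{thm:dense}, although the proof shows how to approximate it by finite-dimensional problems.

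Our algorithms keep a shrinking pool of candidates for each vertex of $H$, and generalize those of \cite{CFGH,FGNRT,AHHM}. The main work is to show that every algorithm implicitly keeps such pools. The impossibility proofs of \cite{AHHM,FF,CP} encode the output by a matching of queried pairs. We instead rank the vertices at each stage by how well they can be predicted, and choose the ranking so that a little advice cannot improve it much. This extremal choice is in the spirit of the conditioning argument of Raghavendra and Tan \cite{RT}. We then show that pairs between unpredictable vertices behave as if they were unexposed. That step is a multi-scale form of the deletion method of R\"odl and Ruci\'nski \cite{RR} (see also \cite{JR}), and resembles presampling for random oracles \cite{Unr,CDGS}. Finally, a network flow, as in the standard proof of Hakimi's theorem, produces the orientation.

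\section{Orientations and plans}\label{sec:plans}

A \emph{weighted graph} is a finite set of vertices $x$ with masses $m_x>0$ and symmetric costs $\kappa_{xy}\ge0$, where $x=y$ is allowed. An ordinary graph has unit masses, and its costs are the entries of its adjacency matrix. An \emph{$\ell$-round plan} for a weighted graph consists of
\begin{itemize}
\item a \emph{deadline} $t(x)\in\{1,\dots,\ell\}$ for every vertex;
\item \emph{payments} $c_{xy}\ge0$ with $c_{xy}+c_{yx}=\kappa_{xy}$, such that $c_{xy}=0$ whenever $t(x)<t(y)$;
\item an integer \emph{round} $1\le\tau_{xy}=\tau_{yx}\le\max(t(x),t(y))$ for every pair of positive cost.
\end{itemize}
The \emph{debt} of $x$ after round $j$ is
\[
d_j(x)=\sum_{y:\ \kappa_{xy}>0,\ \max(t(y),\tau_{xy})>j}m_yc_{xy}.
\]
It vanishes for $j\ge t(x)$. The \emph{width} of the plan is the least $w$ such that
\[
d_0(x)\le w\ \text{ for all }x,\qquad d_{\tau_{xy}-1}(x)+d_{\tau_{xy}-1}(y)\le\delta w\ \text{ whenever }\kappa_{xy}>0.
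\]
We write $\lambda_{\delta,\ell}$ for the least width of an $\ell$-round plan. Lowering costs does not increase it.

The intended meaning is that after round $j$ there are about $b^{d_j(x)}$ candidates for $x$, and that $x$ is chosen after round $t(x)$. The first constraint says that the candidates fit into $G(n,p)$. The second says that we can afford to query all pairs of candidates for $x$ and $y$ in round $\tau_{xy}$.

The vertices with a common deadline form a \emph{batch}, and the \emph{share} of $x$ is $s_x=\sum_{y:t(y)=t(x)}m_yc_{xy}$. We have $s_x\le d_j(x)$ for $j<t(x)$. Hence $s_x+s_y\le\delta w$ for every pair of positive cost inside a batch.

A \emph{batching} of an ordinary graph is an ordered partition of its vertices into batches, together with an orientation in which no arc points to a later batch. Here $s_x$ is the number of arcs from $x$ into its own batch. The width of a batching is the least $w$ such that all out-degrees are at most $w$ and $s_x+s_y\le\delta w$ for all edges inside batches. Directed cycles stay inside batches, and the strong components of any orientation can be ordered to form a batching. Thus $\lambda_\delta$ is the least width of a batching.

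\begin{lemma}\label{lem:batching}
A batching with $r$ batches and width $w$ yields a $(2r-1)$-round plan of width at most $w$. If $H$ is diffuse and $\eps>0$, then there is an $r$ such that, for large $n$, every subgraph $H'$ of $H$ has a batching with at most $r$ batches and width at most $\lambda_\delta(H')+\eps L$.
\end{lemma}

\begin{proof}
Let the tail of each arc pay for it, and give the $j$th batch the deadline $2j-1$. Schedule the arcs from this batch to earlier batches in round $2j-2$, when their heads have no debt left. Schedule the arcs inside it in round $2j-1$, when the debts of their endpoints equal the shares. This proves the first assertion.

For the second, choose $\gamma>0$ such that every set of at most $\gamma k$ vertices spans an $(\eps L/2)$-degenerate graph. Start with an optimal batching of $H'$, and merge two consecutive batches as long as some such pair has at most $\gamma k$ vertices in total. At most $2/\gamma+1$ batches remain. Reorient the edges inside each merged batch so that all shares in it are at most $\eps L/2$.
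\end{proof}

\begin{lemma}\label{lem:mindeg}
For all $\ell\in\N$ and $\eps>0$ there is a $\xi>0$ with the following property. Suppose that $H$ has minimum degree $d$, and that deleting at most $\xi kL$ edges leaves a graph $H'$ with $\lambda_{\delta,\ell}(H')\le w$, where $w\ge L$. Then $d\le(1+\delta/2)w+\eps L$.
\end{lemma}

\begin{proof}
We may assume that $d\ge3w/2$. Write $\xi=\zeta^{\ell+1}$ with $\zeta<1/2$, and fix an optimal plan for $H'$. Let $j$ be the last deadline whose batch $B$ has at least $\zeta^jk$ vertices. It exists because $\sum_{j\ge1}\zeta^j<1$. The later batches have at most $2\zeta|B|$ vertices in total, and at most $\zeta|B|L$ edges were deleted.

For $x\in B$, let $e_x$ be its degree in $H'[B]$, and let $\rho_x$ count the edges of $H$ at $x$ that were deleted or go to later batches. Denoting averages over $B$ by a bar, we have $\bar\rho=O(\zeta L)$. As $x$ pays for all its edges to earlier batches, it has at most $w-s_x$ of them. Therefore
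\[
e_x\ge s_x+d-w-\rho_x.
\]
The graph $H'[B]$ has $\sum_{x\in B}s_x$ edges, so $\bar e=2\bar s$. Thus $\bar s\ge d-w-\bar\rho\ge w/4$ for small $\zeta$. Summing $s_x+s_y\le\delta w$ over the edges of $H'[B]$ gives $\overline{es}\le\delta w\bar s$. On the other hand, $s_x\le w$ and $\overline{s^2}\ge\bar s^2$ give $\overline{es}\ge\bar s^2+(d-w)\bar s-w\bar\rho$. Dividing by $\bar s$, we get $\bar s+d-w\le\delta w+4\bar\rho$, and so $2(d-w)\le\delta w+5\bar\rho$.
\end{proof}

\section{Algorithms}\label{sec:alg}

For $q\in[p,1]$ and a pair $e$ of vertices of $G\sim G(n,p)$, put $\phi_q(e)=q/p$ if $e$ is an edge, and $\phi_q(e)=(1-q)/(1-p)$ otherwise. Then $\Ex\phi_q(e)=1$ and $\phi_q(e)\le b$. Let $I(q)$ be the mean of $\log\phi_q(e)$ when $e$ is made an edge with probability $q$. We have $I(p)=0$ and $I(1)=1$, and for $p=1/2$ this is the function from Section~\ref{sec:intro}.

\begin{proposition}\label{prop:alg}
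Let a number $q_{xy}\in[p,1]$ be given for every pair of distinct $x,y\in[k]$. Assume that either
\begin{enumerate}[(i)]
\item every $q_{xy}$ equals $p$ or $1$, or
\item $p=1/2$, $k=O(L)$, and the $q_{xy}$ belong to a fixed finite set.
\end{enumerate}
Suppose that the weighted graph with unit masses, no loops and costs $\kappa_{xy}=I(q_{xy})$ has $\lambda_{\delta,\ell}\le(1-\eps)L$. Then an $\ell$-adaptive algorithm with $n^\delta$ queries outputs distinct vertices $v_1,\dots,v_k$ such that the following holds with high probability. In case (i), $v_xv_y$ is an edge whenever $q_{xy}=1$. In case (ii), the output spans $\sum_{x<y}q_{xy}+o(L^2)$ edges.
\end{proposition}

\begin{proof}
Fix an optimal plan and let $\zeta=\eps/(3\ell+3)$. We keep disjoint, shrinking pools of candidates for the $v_x$. After round $j<t(x)$, the pool of $x$ will have $\lceil b^{d_j(x)}n^{(\ell+1-j)\zeta}\rceil$ elements, and after round $t(x)$ it will be $\{v_x\}$. The initial pools have at most $2n^{1-2\eps/3}$ elements each, so they fit into $[n]$.

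In round $j$ we query all pairs between the pools of $x$ and $y$ whenever $\tau_{xy}=j$. This takes at most $4k^2n^{(1-\eps)\delta+2\eps/3}\le n^\delta$ queries in total. After round $j$ we perform three steps.
\begin{enumerate}
\item For each $x$ with $t(x)=j$, filter its pool using the $v_y$ with $t(y)<j$ and $\tau_{xy}=j$.
\item Choose the vertices $v_x$ with $t(x)=j$, using the pairs of positive cost in this batch.
\item For each $x$ with $t(x)>j$, filter its pool using the $v_y$ with $\max(t(y),\tau_{xy})=j$.
\end{enumerate}
We do not look at an answer until a step uses it, and no pair is used in two steps. Hence the pairs used by a step are independent of everything that determined its pools.

For a set $\Pi$ of pairs of positive cost, the \emph{tilted law} makes each $xy\in\Pi$ an edge independently with probability $q_{xy}$. Its density with respect to the true law is $W_\Pi=\prod_{xy\in\Pi}\phi_{q_{xy}}$. Under the tilted law, $\log W_\Pi$ has mean $\kappa(\Pi)=\sum_{xy\in\Pi}\kappa_{xy}$. It is constant in case (i), and a sum of bounded independent variables in case (ii).

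To filter a pool, let $\Pi$ be the set of pairs $xy$ in question. We keep a candidate if its pairs to the $v_y$ satisfy $0<W_\Pi\le b^{\kappa(\Pi)+L^{2/3}}$ and contain a number of edges within $L^{2/3}$ of the tilted mean. This event has tilted probability $1-o(1)$, so its true probability is at least $b^{-\kappa(\Pi)}n^{-o(1)}$. By the Chernoff bound, with high probability every filter in Step~3 leaves enough candidates, and every filter in Step~1 leaves at least $b^{s_x}n^\zeta$.

In Step~2, let $W$ be the density for the pairs of positive cost in the batch, and let $W_S$ be its part coming from pairs inside a subset $S$. The total cost inside $S$ is at most $\sum_{x\in S}s_x$. Call a transversal of the pools \emph{good} if $W>0$, the number of edges among these pairs is within $L^{3/2}$ of the tilted mean, and
\[
\log W_S\le\sum_{x\in S}s_x+\zeta L|S|/2\qquad\text{for all }S.
\]
Goodness has tilted probability $1$ in case (i). In case (ii) this probability is $1-o(1)$, by Hoeffding's inequality and a union bound over the $2^{O(L)}$ sets $S$.

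Let $Z$ be the average of $W\mathbf 1_{\mathrm{good}}$ over all transversals, so that $\Ex Z=1-o(1)$. Suppose that two transversals agree exactly on $S$. In the product of their terms, bound one of the two factors $W_S$ by the displayed inequality. What remains has mean at most one. The proportion of pairs of transversals that agree on $S$ is at most $\prod_{x\in S}b^{-s_x}n^{-\zeta}$. Hence $\Ex Z^2\le(1+n^{-\zeta/2})^k=1+o(1)$. So a good transversal exists with high probability, and we choose one.

The conclusion in case (i) follows from the conditions $W_\Pi>0$ and $W>0$. In case (ii) it remains to note that the pairs of cost zero were never looked at, so their edge count is binomial.
\end{proof}

\section{Levels}\label{sec:levels}

We now extract a plan from an arbitrary algorithm. Fix $\eps>0$ and an algorithm that makes at most $n^\delta$ queries and outputs distinct vertices $v_1,\dots,v_k$. We treat two settings together.
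\begin{itemize}
\item In the \emph{copy setting}, success means that $v_xv_y$ is an edge for every $xy\in E(H)$.
\item In the \emph{density setting}, $p=1/2$, $H=K_k$, and success means that the output has edge density at least $\eta$.
\end{itemize}
We assume that the success probability is at least $n^{-o(k)}$. By fixing its random choices, we may take the algorithm to be deterministic. We say that a graph $D$ on $[n]$ \emph{contains} the edge $xy$ of $H$ if $v_xv_y\in D$.

Divide the queries into a fixed number $r$ of \emph{stages}. For an $\ell$-adaptive algorithm the stages are the rounds, and $\cE_0$ is the event of success. For a fully adaptive algorithm, $r$ will be chosen in Section~\ref{sec:copies}. In every run, the sequence of queries can be cut into $r$ intervals, each containing at most $\lceil e(H)/r\rceil$ edges of $H$. There are $n^{O(1)}$ choices of cutting times. We fix one choice that has this property on a set $\cE_0$ of successful runs with $\Prob(\cE_0)\ge n^{-o(k)}$. Let $Q_j$ be the set of pairs queried in the first $j$ stages.

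Implied constants may depend on $\eps$ and $r$. Put $\Lambda=\sqrt L+\log k=o(L)$. Let $M$ be an integer tending to infinity so slowly that
\[
M^{3M+3}\Lambda=o(L)\qquad\text{and}\qquad M\log(1/\Prob(\cE_0))\le kL.
\]

A \emph{level system} consists of an integer $N$ and functions $h_0\ge h_1\ge\dots\ge h_r$ from $[n]$ to $\{0,1,\dots,\lceil L\rceil\}$, depending on $G$ and subject to two conditions. The first is that $\sum_ub^{-h_j(u)}\le N$ always holds. To state the second, let $\bar h_j$ be $h_j$ rounded down to a multiple of $\eps L$, and let
\[
T_j=\{uu':\bar h_j(u)+\bar h_j(u')\le(\delta+\eps)L\}.
\]
Explore $G$ as follows: in stage $j$, expose all pairs of $T_{j-1}$ and perform stage $j$ of the algorithm. Let $\cF_j$ be the $\sigma$-algebra generated by the first $j$ stages of this exploration. The second condition is that $h_j$ is $\cF_j$-measurable.

Put $J_0=\emptyset$ and $J_j=Q_j\setminus T_{j-1}$. The pairs exposed by time $j\ge1$ are those of $T_{j-1}\cup J_j$. Conditionally on $\cF_j$, all other pairs are independent and are edges with probability $p$.

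Choose a level system and a nonempty event $\cE\subseteq\cE_0$ that minimize
\[
\Psi=\max_{G\in\cE}\sum_{j=0}^r\sum_{x=1}^kh_j(v_x)+M\log\frac1{\Prob(\cE)}+N.
\]
The constant system $h_j=\lceil L\rceil$ with $\cE=\cE_0$ shows that $\Psi=O(kL)$. Hence
\begin{equation}\label{eq:basic}
N=O(kL),\qquad\log N=O(\Lambda),\qquad\Prob(\cE)\ge b^{-O(kL/M)}.
\end{equation}
A statement holds \emph{typically} if its probability conditional on $\cE$ is $1-o(1)$.

A \emph{forecast} at time $j$ is an $\cF_j$-measurable function $\mu:[n]\to[0,1]$ with $\sum_u\mu(u)\le1$. Its \emph{gain} is $\sum_x\max\{0,h_j(v_x)+\log\mu(v_x)\}$.

\begin{lemma}\label{lem:forecast}
Let $s\ge k$, and fix a family of at most $b^s$ forecasts. Conditionally on $\cE$, with probability at least $1-b^{-s}$ all of them have gain at most $4Ms$.
\end{lemma}

\begin{proof}
Otherwise some forecast $\mu$, at a time $j$, has gain more than $4Ms$ on an event $\cE'\subseteq\cE$ with $\Prob(\cE')\ge b^{-2s}\Prob(\cE)$. Replace $h_i$ by $\min(h_i,\lceil-\log\mu\rceil)$ for all $i\ge j$, and $N$ by $N+1$. The sets $T_i$ can only grow. By induction on $i$, the new exploration knows at time $i$ everything that the old one knew, so we again have a level system. Replace $\cE$ by $\cE'$. The first term of $\Psi$ drops by more than $4Ms-k$, and the other two increase by at most $2Ms+1$ together. This contradicts minimality.
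\end{proof}

The \emph{weight} of a graph $D$ on $[n]$ at time $j$ is $\sum_{uu'\in D}b^{-h_j(u)-h_j(u')}$. We call $D$ \emph{light} at time $j$ if it is $\cF_j$-measurable and its weight is always at most $b^{-2\beta}$, where $\beta=M^2\Lambda$. A pair outside $T_j$ has weight at most $n^{-\delta-\eps}$. Therefore
\begin{equation}\label{eq:querylight}
Q\setminus T_j\text{ is light at time $j$ for every $\cF_j$-measurable set $Q$ of at most $n^\delta$ pairs.}
\end{equation}

\begin{lemma}\label{lem:light}
Fix a family of $b^{O(k\Lambda)}$ light graphs. Typically, each of them contains $O(kL/M)$ edges of $H$.
\end{lemma}

\begin{proof}
Let $D$ be light at time $j$. Put $a(u)=\sum_{u':uu'\in D}b^{-h_j(u')}$, and call $u$ \emph{heavy} if $a(u)>b^{-\beta}$. We have $\sum_ub^{-h_j(u)}a(u)\le2b^{-2\beta}$. So the function equal to $b^{\beta-h_j(u)}/2$ on heavy vertices, and to zero elsewhere, is a forecast.

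For a set $Z\subseteq[n]$ with $|Z|\le4kM^2/L$, say that $Z$ \emph{covers} $u$ if $u$ has a non-heavy $D$-neighbor in $Z$. The function equal to $b^{\beta-h_j(u)}/k$ on the covered vertices, and to zero elsewhere, is also a forecast.

There are $b^{O(kM^2)}\le b^{O(k\Lambda)}$ sets $Z$. By Lemma~\ref{lem:forecast}, typically all these forecasts, for all $D$ in the family, have gain $O(Mk\Lambda)$. Then only $O(k/M)$ of the $v_x$ are heavy, and each $Z$ covers only $O(k/M)$ of them.

Let $U$ be the set of those $x$ that have at least $L/M$ neighbors $y$ in $H$ with $v_xv_y\in D$ and $v_y$ not heavy. Put each $v_y$ into $Z$ independently with probability $M^2/L$. For $x\in U$, the vertex $v_x$ is then covered with probability at least $1-e^{-M}$. By Markov's inequality, some outcome has $|Z|\le4kM^2/L$ and covers at least half of these vertices. Thus $|U|=O(k/M)$. Only $O(k\Delta/M)$ edges of $H$ meet $U$ or a heavy vertex, and $D$ contains at most $kL/M$ of the others.
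\end{proof}

From now on we write $h_j(x)$ for $h_j(v_x)$. By the pigeonhole principle, there is a
\[
\theta\in\{M^3\Lambda,\,M^6\Lambda,\,\dots,\,M^{3M}\Lambda\}
\]
such that at most $(r+1)k/M$ vertices $x$ have some level $h_j(x)$ in $(\theta,M^3\theta]$. Take the least such $\theta$; it depends on $G$. Discard these vertices, and also those with $h_r(x)>\theta$. The uniform distribution on the output is a forecast at time $r$. So by Lemma~\ref{lem:forecast}, typically only $o(k)$ vertices are discarded. Let $K$ be the set of remaining vertices of $H$.

For $x\in K$, let $t(x)$ be the least $j\ge1$ with $h_j(x)\le\theta$, and put $A_j=\{x\in K:t(x)\le j\}$. Let $\tau_{xy}$ be the least $j\ge1$ with $v_xv_y\in T_{j-1}$, or $\infty$ if there is none. Since $\delta\ge1$ and $\theta=o(L)$,
\begin{equation}\label{eq:tau}
\tau_{xy}\le\min(t(x),t(y))+1,\qquad h_{\tau_{xy}-1}(x)+h_{\tau_{xy}-1}(y)\le(\delta+3\eps)L.
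\end{equation}
An edge $xy$ of $H[K]$ is \emph{$i$-live} if $\tau_{xy}>i$, or if both $t(x)$ and $t(y)$ exceed $i$. Let $E_i$ be the set of $i$-live edges that are not contained in $J_i$.

We partition $K$ into \emph{groups}. A \emph{block} is the set of edges of $H$ between two given groups, or inside one group.
\begin{itemize}
\item In the copy setting, the groups are singletons and $q_{xy}=1$ for all edges of $H$.
\item In the density setting, the groups are the classes of vertices with equal values of $t,\bar h_0,\dots,\bar h_r$. There are $O(1)$ of them. We let $q_{xy}$ be the maximum of $1/2$ and the density of $G$ on the block of $xy$.
\end{itemize}
The values $t$ and $\tau$ are constant on groups and blocks, respectively. Put $g_{xy}=\log\phi_{q_{xy}}(v_xv_y)\le1$. On $\cE$, the sum of $g$ over a block equals the size of the block times its value $I(q)$. We call this non-negative number the \emph{cost} of the block.

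The \emph{profile} of $G$ consists of $\theta$, the array $(h_j(x))_{j,x}$, and the values of $q$ on the blocks. It determines $K$, $t$ and $\tau$, and there are $b^{O(k\Lambda)}$ possible profiles. For a fixed profile, define the $\cF_i$-measurable pools
\[
P_x^i=\{u\in[n]:h_j(u)=h_j(x)\text{ for all }j\le i\},
\]
where the numbers $h_j(x)$ are read from the profile. We have $|P_x^i|\le Nb^{h_i(x)}$.

A \emph{test} at time $i$, for a fixed profile, is a list of at most $2kL$ \emph{positions} together with a set $F$ of pairs of positions. Each position $a$ is a copy of some $x\in K$, and inherits its levels and its pool $P_a=P_x^i$. Each pair in $F$ is a copy of an $i$-live edge, and inherits its values of $q$ and $\tau$.

\begin{lemma}\label{lem:test}
For every test at time $i$ there is an $\cF_i$-measurable graph $D$ of weight at most $b^{-\theta+O(\Lambda)}$ at time $i$ such that, with probability at least $1-2b^{-kL/\sqrt M}$,
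\begin{equation}\label{eq:test}
\sum_u\ \prod_{aa'\in F:\ u_au_{a'}\notin D\cup J_i}\phi_{q_{aa'}}(u_au_{a'})\ \le\ b^{2kL/\sqrt M}\prod_a|P_a|.
\end{equation}
The sum is over all tuples of distinct vertices $u_a\in P_a$.
\end{lemma}

\begin{proof}
Call $aa'\in F$ \emph{old} if $\tau_{aa'}\le i$. Then all pairs between $P_a$ and $P_{a'}$ are exposed by time $i$. Since the pair is $i$-live, both $h_i(a)$ and $h_i(a')$ exceed $\theta$. The \emph{rank} of a position $a$ is $h_i(a)$, and the rank of a pair is the larger rank of its ends.

The pools depend on $G$, so we first consider an arbitrary deterministic family of sets $P_a$ with $|P_a|\le Nb^{h_i(a)}$, in which sets of different ranks are disjoint. We construct graphs $D_\rho$ for $\rho=0,1,\dots,\lceil L\rceil$ in turn. For a tuple $u$ of distinct vertices indexed by the positions of rank at most $\rho$, let $W_\rho(u)$ be the product of $\phi_{q_{aa'}}(u_au_{a'})$ over the old pairs of rank at most $\rho$ with $u_au_{a'}\notin D_0\cup\dots\cup D_\rho$. Put
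\[
Z_{-1}=1,\qquad Z_\rho=\sum_uW_\rho(u),\qquad Y_\rho=Z_{\rho-1}\prod_{h_i(a)=\rho}|P_a|,\qquad m_\rho=\lceil(kL)^4b^\rho\rceil.
\]
A \emph{candidate} for $D_\rho$ is a set of at most $m_\rho(2kL)^2$ vertex pairs, each lying between $P_a$ and $P_{a'}$ for some old pair $aa'$ of rank $\rho$. Let $D_\rho$ be the first candidate, in a fixed order, for which $Z_\rho\le bY_\rho$. If there is none, the construction fails at step $\rho$.

To bound the probability of this failure, condition on $G[U]$, where $U$ is the union of the sets of rank less than $\rho$. This determines $D_0,\dots,D_{\rho-1}$, the number $Y_\rho$, and all factors of smaller rank. If $Y_\rho=0$, there is no failure. Otherwise, let
\[
X=\sum_{u^1,\dots,u^{m_\rho}}\ \prod_{s=1}^{m_\rho}W_\rho(u^s),
\]
where the $s$th factor is computed with $D_\rho$ equal to the set of vertex pairs onto which $u^1,\dots,u^{s-1}$ map the old pairs of rank $\rho$. In each term, a vertex pair contributes at most one factor of rank $\rho$, and such a pair does not lie inside $U$. So the conditional mean of $X$ is at most $Y_\rho^{m_\rho}$. If step $\rho$ fails, then summing over $u^{m_\rho},\dots,u^1$ in this order shows that $X>(bY_\rho)^{m_\rho}$. By Markov's inequality, step $\rho$ fails with probability at most $b^{-m_\rho}$.

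Step $\rho$ involves only the sets of rank at most $\rho$. By \eqref{eq:basic}, there are at most $(n+1)^{2kLNb^\rho}=b^{O((kL)^3b^\rho)}$ choices for these. Hence, with probability at least $1-b^{-kL}$, the construction succeeds for all families simultaneously.

Apply the construction to the actual pools. Let $D=\bigcup_\rho D_\rho$ if it succeeds, and $D=\emptyset$ otherwise. It looks only at exposed pairs, so both $D$ and the event of success are $\cF_i$-measurable. The weight of $D$ is at most $\sum_\rho m_\rho(2kL)^2b^{-\rho-\theta}=b^{-\theta+O(\Lambda)}$.

The factors in \eqref{eq:test} that come from pairs that are not old involve vertex pairs outside $T_{i-1}\cup J_i$, where $T_{-1}=\emptyset$. These are unexposed at time $i$. Thus, when the construction succeeds, the conditional mean of the left-hand side given $\cF_i$ is $Z_{\lceil L\rceil}\le b^{L+2}\prod_a|P_a|$. Markov's inequality finishes the proof.
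\end{proof}

The next two inequalities say that an algorithm must pay for its edges with its levels.

\begin{proposition}\label{prop:ineq}
Typically, the following hold for all $S\subseteq K$, with uniform error terms. For $0\le i\le r$,
\begin{equation}\label{eq:C}
\sum_{xy\in E_i:\ x,y\in S}g_{xy}\le\sum_{x\in S}h_i(x)+o(kL).
\end{equation}
For $0\le i<j\le r$, if $S\cap A_j=\emptyset$, then
\begin{equation}\label{eq:B}
\sum_{x\in S}\ \sum_{y:\ xy\in E_i,\ \max(t(y),\tau_{xy})\le j}g_{xy}\le\sum_{x\in S}\big(h_i(x)-h_j(x)\big)+o(kL).
\end{equation}
\end{proposition}

\begin{proof}
For every profile we use two kinds of tests at time $i$.
\begin{itemize}
\item Given $S$, the positions are the elements of $S$, and $F$ consists of the $i$-live edges inside $S$.
\item Given $j>i$ and $x\in K\setminus A_j$, let $Y_x$ be the set of those $y$ for which $xy$ is an $i$-live edge and $\max(t(y),\tau_{xy})\le j$. The positions are the elements of $Y_x$ and $s=\lceil kL\rceil$ copies of $x$, and $F$ joins each copy to each element of $Y_x$.
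\end{itemize}
There are $b^{O(k\Lambda)}$ tests in all. By \eqref{eq:basic} and a union bound, typically they all satisfy \eqref{eq:test}.

Since $\theta\ge M^3\Lambda$, the graph $D$ of a test of the first kind is light. So is the union over $x$ of the graphs $D_x$ of the tests of the second kind, for a fixed profile and fixed $i,j$. By Lemma~\ref{lem:light}, typically each of these graphs contains $o(kL)$ edges of $H$. As $g\le1$, it is enough to prove \eqref{eq:C} and \eqref{eq:B} with the edges in $D$ and $D_x$ omitted. We now use the tests for the actual profile.

For \eqref{eq:C}, keep only the term $u_x=v_x$ on the left of \eqref{eq:test}, and use $\log|P_x^i|\le h_i(x)+O(\Lambda)$.

For \eqref{eq:B}, define
\[
W_x(u)=\prod_{y\in Y_x:\ uv_y\notin D_x\cup J_i}\phi_{q_{xy}}(uv_y),\qquad z_x=\lfloor\log W_x(v_x)\rfloor\le\Delta,
\]
and let $P_x'=\{u\in P_x^j:W_x(u)\ge b^{z_x}\}$. This set contains $v_x$ and lies in $P_x^i$. It avoids the vertices $v_y$ with $y\in Y_x$, because its elements have $h_j>\theta$. In \eqref{eq:test}, keep the terms in which each $y\in Y_x$ is mapped to $v_y$ and the copies of $x$ are mapped into $P_x'$. If $|P_x'|>s$, we obtain
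\[
(|P_x'|-s)^s\,b^{sz_x}\le b^{2kL/\sqrt M}\,n^k\,|P_x^i|^s\le b^{2s}|P_x^i|^s.
\]
In either case,
\begin{equation}\label{eq:small}
\log|P_x'|\le\max\{0,h_i(x)-z_x\}+O(\Lambda).
\end{equation}

Let $\mu$ be $1/k$ times the sum of the uniform distributions on those $P_x'$ for which $z_x\ge0$. We claim that $\mu$ is the value of one of $b^{O(k\theta)}$ forecasts at time $j$. Indeed, specify the profile, the non-negative integers $z_x$ with their indices, and the place of each $v_y$, $y\in A_j$, in the increasing list of the vertices with $h_j\le\theta$. This list is $\cF_j$-measurable and has at most $Nb^\theta$ elements. These data and $\cF_j$ determine $\mu$, because all pairs $uv_y$ with $u\in P_x^j$ and $y\in Y_x$ lie in $T_{j-1}$. If the data are inconsistent with $\cF_j$, let the forecast be zero.

Apply Lemma~\ref{lem:forecast} to this family, for each of the $M$ possible values of $\theta$. Typically the gain of $\mu$ is $O(Mk\theta)$. Every $x\in K\setminus A_j$ has $h_j(x)>M^3\theta$, by the choice of $K$. So by \eqref{eq:small}, every $x$ with
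\[
z_x>h_i(x)-h_j(x)+M^3\theta
\]
contributes at least $M^3\theta-O(\Lambda)$ to the gain. There are therefore $O(k/M^2)$ such vertices, and each has $\log W_x(v_x)\le\Delta$. All other $x$ satisfy $\log W_x(v_x)\le h_i(x)-h_j(x)+o(L)$. Summing over $S$ proves \eqref{eq:B}.
\end{proof}

We use the following form of the max-flow min-cut theorem. Suppose that finitely many items have non-negative costs, that finitely many accounts have non-negative capacities, and that each item may be paid from a prescribed set of accounts. Then the least possible unpaid cost is the maximum, over sets $\mathcal A$ of accounts, of the cost of the items all of whose accounts lie in $\mathcal A$, minus the capacity of $\mathcal A$. If the data are integers, some optimal payment is integral.

\begin{proposition}\label{prop:plan}
Suppose that the algorithm is $\ell$-adaptive. Typically, there is a weighted graph on the groups $X$, with masses $|X|$ and $\lambda_{\delta,\ell}\le(1+3\eps)L$, such that $\kappa\le I(q)$ on every block and
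\[
\sum_{xy\in E(H[K])}\big(I(q_{xy})-\kappa_{xy}\big)=o(kL).
\]
Here $\kappa_{xy}$ is the cost between the groups of $x$ and $y$. In the copy setting, this weighted graph is a subgraph of $H$.
\end{proposition}

\begin{proof}
The set $Q_j$ is $\cF_{j-1}$-measurable, so $J_j$ is light at time $j-1$ by \eqref{eq:querylight}. By Lemma~\ref{lem:light} and $g\le1$, typically \eqref{eq:C} and \eqref{eq:B} remain true when $E_i$ is replaced by the set of all $i$-live edges.

Give each group $X$ accounts numbered $1,\dots,t(X)$. Account $j<t(X)$ has capacity $\sum_{x\in X}(h_{j-1}(x)-h_j(x))$. The \emph{final} account, numbered $t(X)$, has capacity $\sum_{x\in X}h_{t(X)-1}(x)$. The block between $X$ and $Y$ may be paid from account number $\max(t(Y),\tau_{XY})$ of $X$, if that account exists, and symmetrically by $Y$.

Fix a set $\mathcal A$ of accounts. The blocks all of whose accounts lie in $\mathcal A$ fall into the following classes, for $j=1,\dots,\ell$.
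\begin{itemize}
\item Blocks with no account and $\max(t(X),t(Y))=j$. These are $j$-live and lie inside $A_j$, where $h_j\le\theta$. By \eqref{eq:C} their cost is $o(kL)$.
\item Blocks payable from a non-final account numbered $j$. These are $(j-1)$-live. By \eqref{eq:B} with $i=j-1$, their cost exceeds the capacity of these accounts in $\mathcal A$ by at most $o(kL)$.
\item Blocks payable from final accounts numbered $j$. Let $S$ be the union of the groups that have such an account in $\mathcal A$. The blocks are $(j-1)$-live and lie inside $S\cup A_{j-1}$. By \eqref{eq:C} their cost is at most $\sum_{x\in S}h_{j-1}(x)+o(kL)$.
\end{itemize}
Here we used that the costs of blocks are non-negative. It follows that all but $o(kL)$ of the total cost can be paid. In the copy setting, we choose an integral payment.

Let $c_{XY}$ be the amount that $X$ pays for the block $XY$, divided by $|X||Y|$, and put $\kappa_{XY}=c_{XY}+c_{YX}$. Together with $t$ and $\tau$, this is a plan. The debt $d_j(X)$ is the amount paid from the accounts of $X$ numbered above $j$, divided by $|X|$. So it is at most the average of $h_j$ on $X$, and \eqref{eq:tau} bounds the width. Finally, the difference between $\binom{|X|}2$ and $|X|^2/2$ changes the total cost by only $O(k)$.
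\end{proof}

\section{Copies of a given graph}\label{sec:copies}

\begin{proof}[Proof of Theorem~\ref{thm:rounds}]
Part (a) is case (i) of Proposition~\ref{prop:alg}. For part (b), apply Proposition~\ref{prop:plan} in the copy setting with $\eps/3$ in place of $\eps$. The discarded vertices meet only $o(kL)$ edges, and we keep them as isolated vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adaptive}]
Part (a) follows from Lemma~\ref{lem:batching} and Theorem~\ref{thm:rounds}(a).

For part (b), choose $\gamma>0$ such that every set $S$ of at most $\gamma k$ vertices spans at most $\eps L|S|$ edges. Choose a constant $r$ with $e(H)/r\le\gamma\eps kL$, and apply Section~\ref{sec:levels} in the copy setting. We have
\[
J_j\subseteq(Q_j\setminus Q_{j-1})\cup(Q_{j-1}\setminus T_{j-1}).
\]
By the choice of stages, \eqref{eq:querylight} and Lemma~\ref{lem:light}, typically each $J_j$ contains at most $\gamma\eps kL+o(kL)$ edges of $H$. Fix a graph in $\cE$ for which this and all the typical statements of Section~\ref{sec:levels} up to Proposition~\ref{prop:ineq} hold.

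Let $S_j=\{x\in K:t(x)\in\{j,j+1\}\}$. Call an edge \emph{bad} if, for some $j\ge1$, it lies inside $S_j$ and is contained in $J_j$. Since $\sum_j|S_j|\le2k$, the sets $S_j$ of size at most $\gamma k$ span at most $2\eps kL$ edges together. There are at most $2/\gamma$ larger sets. Hence there are at most $5\eps kL$ bad edges, and we delete them.

Give each vertex $x$ with $t(x)=j+1$ two accounts. The first has capacity $h_0(x)-h_j(x)$ and may pay for the edges $xy$ with $\max(t(y),\tau_{xy})\le j$. The second has capacity $h_j(x)$ and may pay for the edges $xy$ with $\max(t(y),\tau_{xy})=j+1$. Each remaining edge of $H[K]$ has cost one. We check the cut condition class by class, as in Proposition~\ref{prop:plan}.
\begin{itemize}
\item If an edge has no account, then by \eqref{eq:tau} its ends have the same deadline $j$, and $\tau=j+1$. As it is not bad, it belongs to $E_j$. By \eqref{eq:C} for $A_j$, there are $o(kL)$ such edges.
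\item The edges payable from first accounts are controlled by \eqref{eq:B} with $i=0$, since $E_0$ consists of all edges of $H[K]$.
\item An edge payable from the second account of a vertex with deadline $j+1$ is $j$-live, and by \eqref{eq:tau} it lies inside $S_j$. As it is not bad and $J_0=\emptyset$, it belongs to $E_j$. So these edges are controlled by \eqref{eq:C} at time $j$, applied to the paying vertices together with $A_j$.
\end{itemize}
Thus some integral payment leaves only $o(kL)$ edges unpaid. Delete these, and the edges at discarded vertices. Orient every other edge away from the vertex that pays for it.

With the batches given by $t$, this is a batching. The out-degree of $x$ is at most $h_0(x)\le\lceil L\rceil$, and its share is at most $h_{t(x)-1}(x)$. A paid edge inside batch $j$ has $\tau\le j$. So by \eqref{eq:tau} and the monotonicity of the levels, the shares of its ends add up to at most $(\delta+3\eps)L$. Replacing $\eps$ by $\eps/6$ proves (b).

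For part (c), keep $\eps$ and $\gamma$ as above, and take $r$ from Lemma~\ref{lem:batching}. Apply (b) with a much smaller parameter $\xi$. After deleting at most $\xi kL$ edges, we obtain a batching with at most $r$ batches and width at most $w=(1+2\eps)L$.

Let $X_0$ consist of the vertices whose share exceeds $\delta w/2$, and of those that meet more than $\eps L$ deleted edges. Within one batch, the vertices of the first kind span only deleted edges. Since $H$ is locally dense, $|X_0|\le\gamma k/2$ if $\xi$ is small enough. Starting from $X_0$, repeatedly add a vertex that has more than $2\eps L$ neighbors in the current set. If $X_0\ne\emptyset$ and the set reached size $2|X_0|$, it would span more than $2\eps L|X_0|$ edges, contrary to the choice of $\gamma$. So the process stops at a set $X$ with $|X|\le\gamma k$, and $H[X]$ is $2\eps L$-degenerate.

Make $X$ a new first batch, orient $H[X]$ with out-degrees at most $2\eps L$, and direct all other edges at $X$ into $X$. Restore the remaining deleted edges, in any direction that does not point to a later batch. Outside $X$, out-degrees are at most $w+3\eps L$ and shares are at most $\delta w/2+\eps L$. Hence $\lambda_\delta(H)\le(1+5\eps)L$, and $\eps$ was arbitrary.
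\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:regular}]
Let $w=d/(1+\delta/2)$. Put each vertex independently into the second of two batches with probability $2\delta/(2+\delta)$, and into the first one otherwise. By the Chernoff bound and the Lov\'asz local lemma, there is an outcome in which every vertex has at most $(1-\delta/2)w+o(L)$ neighbors in the first batch and at most $\delta w+o(L)$ in the second. Inside each batch, choose an orientation in which in- and out-degrees differ by at most one. The resulting batching has width at most $w+o(L)$. Lemma~\ref{lem:batching} and Theorem~\ref{thm:rounds}(a) give the three-round algorithm.

The impossibility result for $\ell$ rounds follows from Theorem~\ref{thm:rounds}(b) and Lemma~\ref{lem:mindeg}. For fully adaptive algorithms, use Theorem~\ref{thm:adaptive}(b), then Lemma~\ref{lem:batching}, and then Lemma~\ref{lem:mindeg}. The number of rounds in Lemma~\ref{lem:batching} does not depend on $H'$, so the proportion of deleted edges can be chosen last.
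\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
Let $\lambda=\lambda_1(H)$ in the first case and $\lambda=2d/3$ in the second. In both cases $\lambda=\Theta(\Delta)$. An algorithm with $Q$ queries in $G(\infty,p)$ involves at most $2Q+k$ vertices, so it can be run in $G(n,p)$ whenever $n\ge2Q+k$. Now apply Theorem~\ref{thm:adaptive} or Corollary~\ref{cor:regular} with $\delta=1$ and $n=\lceil p^{-(1\pm\eps)\lambda}\rceil$.
\end{proof}

\section{Dense subgraphs}\label{sec:dense}

In this section $p=1/2$.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
We first show that a little mass can be traded for density. Take a weighted graph of mass $\alpha$ and density $\eta'$, with an $\ell$-round plan of width at most one. Add a vertex of mass $\xi$ and deadline $1$, with no loop. Join it to every other vertex by a pair of cost $1$, scheduled in round $1$ and paid by the other vertex. The width is now at most $1+2\xi$, and dividing all masses by $1+2\xi$ restores width at most one. The new density is
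\[
\frac{\eta'\alpha^2+2\xi\alpha+\xi^2/2}{(\alpha+\xi)^2}.
\]
As $\eta<1$, for each small $\xi>0$ this exceeds $\eta$ whenever $\eta'\ge\eta-o(1)$.

For the lower bound on $\alpha_\star$, we may therefore start from a weighted graph of mass $\alpha$, width at most one, and density greater than $\eta$. Replace each vertex $x$ by $\lfloor(1-\eps)m_xL\rfloor$ vertices of unit mass, and put $q_{xy}=\psi(\kappa_{xy})$. The inherited plan has width at most $(1-\eps)L$. Case (ii) of Proposition~\ref{prop:alg} gives $\alpha_\star(\delta,\ell,\eta)\ge(1-\eps)\alpha$.

Conversely, suppose that an $\ell$-adaptive algorithm finds $\lceil\alpha L\rceil$ vertices of density at least $\eta$ with high probability. Apply Proposition~\ref{prop:plan} in the density setting, and divide all masses by $(1+3\eps)L$. We obtain a weighted graph with $\lambda_{\delta,\ell}\le1$ and mass $\alpha/(1+3\eps)-o(1)$. Since $\psi(I(q))=q$ for $q\ge1/2$ and $\psi$ is uniformly continuous, its density is at least $\eta-o(1)$. The first paragraph raises the density above $\eta$ with an arbitrarily small loss of mass. Letting $\eps\to0$ completes the proof.
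\end{proof}

The weighted graph constructed in this proof has at most $\ell(2+1/\eps)^{\ell+1}+1$ vertices. Thus the supremum over weighted graphs of this size determines $\alpha_\star(\delta,\ell,\eta)$ within a factor $1+3\eps$.

As an example, take $\delta=1$ and two vertices of masses $0.54$ and $1.46$, with $\kappa_{11}=1$, $\kappa_{12}=25/27$ and $\kappa_{22}=50/73$. Give them deadlines $1$ and $3$, and schedule these three pairs in rounds $1$, $2$ and $3$. The width is one and the density exceeds $0.966$. So three rounds and $n$ queries suffice to find $2\log n$ vertices of density $0.966$. The greedy algorithm of Das Sarma, Deshpande and Kannan \cite{DDK} reaches $0.951$.

\begin{proof}[Proof of Theorem~\ref{thm:hierarchy}]
Define the \emph{value} of a weighted graph as $\sum_{x,y}m_xm_y\sqrt{\kappa_{xy}}$. Let $\sigma_\ell$ be the supremum of the value over weighted graphs of mass one with $\lambda_{\delta,\ell}\le1$, and put $\sigma_0=0$. For such a graph,
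\begin{equation}\label{eq:total}
\sum_{x,y}m_xm_y\kappa_{xy}=2\sum_xm_xd_0(x)\le2,
\end{equation}
so $\sigma_\ell\le\sqrt2$. A single vertex with a loop of cost $\delta$ shows that $\sigma_1>0$.

Let $C=\sqrt{(\ln2)/2}$. By Pinsker's inequality, $\psi(c)-1/2\le C\sqrt c$, and the ratio of the two sides tends to one as $c\to0$. Multiplying all masses by $\alpha$ and dividing all costs by $\alpha$ preserves the debts. Hence a weighted graph of mass $\alpha$ with $\lambda_{\delta,\ell}\le1$ has density at most $1/2+C\sigma_\ell/\sqrt\alpha$. Rescaling a fixed graph of mass one and value $\sigma$ gives density $1/2+(1+o(1))C\sigma/\sqrt\alpha$ as $\alpha\to\infty$. Since $I(\eta)\sim(\eta-1/2)^2/C^2$, Theorem~\ref{thm:dense} shows that $I(\eta)\alpha_\star(\delta,\ell,\eta)\to\sigma_\ell^2$.

It remains to show that $\sigma_\ell>\sigma_{\ell-1}$ implies $\sigma_{\ell+1}>\sigma_\ell$. Take a weighted graph of mass one and value $\sigma\ge(\sigma_\ell+\sigma_{\ell-1})/2$, with an $\ell$-round plan of width at most one. Let $X$ be the set of vertices with $d_0(x)\le\delta/2$, and let $m$ be its mass.

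Every pair scheduled in round $1$ meets $X$. By \eqref{eq:total} and the Cauchy--Schwarz inequality, setting the costs of these pairs to zero lowers the value by at most $2\sqrt m$. If $\ell=1$, no cost remains. Otherwise, decrease every round by one and replace each deadline $t$ by $\max(t-1,1)$. The new debt after round $j$ is at most the old debt after round $j+1$, so this is an $(\ell-1)$-round plan of width at most one. In either case $\sigma-2\sqrt m\le\sigma_{\ell-1}$. Thus
\[
m\ge m_0:=(\sigma_\ell-\sigma_{\ell-1})^2/16>0.
\]

Now return to the original plan, and increase all rounds and deadlines by one. Add a vertex of mass $\xi$ and deadline $1$. Join it to each $x\in X$ by a pair of cost $(1-\delta/2)/\xi$, scheduled in round $1$ and paid by $x$. All initial debts are still at most one, the new vertex has no debt, and after round $1$ the old initial debts remain. So this is an $(\ell+1)$-round plan of width at most one. The value has increased by $2m\sqrt{\xi(1-\delta/2)}$. Rescaling to mass one and letting $\sigma\to\sigma_\ell$, we obtain
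\[
\sigma_{\ell+1}\ge\frac{\sigma_\ell+2m_0\sqrt{\xi(1-\delta/2)}}{(1+\xi)^{3/2}}.
\]
As $\delta<2$, the right-hand side exceeds $\sigma_\ell$ for small $\xi$.
\end{proof}

\end{document}
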